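\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\YY}{\mathcal Y}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Well-posedness in the energy space for a supercritical wave equation]{Global well-posedness in the energy space for a supercritical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy-supercritical equation $\partial_{tt}u-\Delta u+u^5\log^a(2+u^2)=0$ in $\R^3$. If $a>0$ is below a universal threshold, we show that every datum of finite energy has exactly one weak solution. This solution conserves the energy, depends continuously on the datum and scatters. No symmetry, smallness, extra regularity or energy inequality is assumed. In the radial class, well-posedness holds for all $a\le 4/3$.
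\end{abstract}
\maketitle

\section{Introduction}
This paper concerns real solutions on $\R\times\R^3$ of the defocusing problem
\begin{equation}\label{eq:nlw}
\partial_{tt}u-\Delta u+f(u)=0,\qquad u[0]=\xi ,
\end{equation}
where $u[t]:=(u(t),\partial_tu(t))$ and, unless stated otherwise,
\[
f(s)=s^5\log^a(2+s^2),\qquad a\ge0 .
\]
With $F(s):=\int_0^sf$, the energy of a pair $\xi=(u_0,u_1)$ is
\[
E(\xi):=\int \frac12|u_1|^2+\frac12|\nabla u_0|^2+F(u_0)\,\mathrm dx .
\]
For $a=0$ both the equation and the energy are invariant under $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$. For $a>0$ the equation is energy-supercritical: at frequency $\lambda$ it behaves like a quintic equation with coupling $\log^a\lambda$, so that even data of small energy can be strongly nonlinear. Our aim is to show that it can nevertheless be well-posed in the energy space.

We set $\HH:=\dot H^1\times L^2$ and $\YY:=\dot H^{-1/4}\times\dot H^{-5/4}$, with their Hilbert norms. The \emph{energy space} is $\EE:=\{\xi\in\HH: E(\xi)<\infty\}$. Convergence in $\EE$ means convergence in $\HH$ together with convergence of the energy. A \emph{weak solution} on an interval $J$ is a distributional solution for which $u[\cdot]:J\to\HH$ is weakly continuous. Any distributional solution with $u[\cdot]\in L^\infty_{loc}(J,\HH)$ has such a representative.

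\begin{theorem}\label{thm:main}
There is a universal $a_0>0$ such that the following holds for $0\le a<a_0$ and every $\xi\in\EE$.
\begin{enumerate}[(i)]
\item Problem \eqref{eq:nlw} has a global weak solution $u$. Every weak solution with datum $\xi$ coincides with $u$ on its interval of definition.
\item $E(u[t])=E(\xi)$ for all $t$, and $(t,\xi)\mapsto u[t]$ is continuous from $\R\times\EE$ to $\EE$.
\item If $0<\theta<1$ and $u,v$ are solutions with energy at most $E_0$ and $\norm{u[0]-v[0]}_\YY\le\frac12$, then
\[
\sup_{t\in\R}\norm{u[t]-v[t]}_\YY\le C(a,\theta,E_0)\,\norm{u[0]-v[0]}_\YY^\theta .
\]
\item There are free waves $u_\pm$ with $\norm{u[t]-u_\pm[t]}_\HH\to0$ as $t\to\pm\infty$.
\item If $\xi\in(\dot H^1\cap\dot H^2)\times H^1$, then $u[t]$ stays bounded in this space. If $\xi$ is smooth and compactly supported, then $u$ is smooth.
\end{enumerate}
\end{theorem}

For radial solutions we obtain an explicit range, which contains Tao's equation $a=1$.

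\begin{theorem}\label{thm:radial}
Let $0\le a\le 4/3$. For every radial $\xi\in\EE$, problem \eqref{eq:nlw} has exactly one global radial weak solution whose energy is locally bounded in time. Statement (ii) of Theorem~\ref{thm:main} holds on the radial part of $\EE$.
\end{theorem}

Global weak solutions of defocusing wave equations were constructed by compactness in \cite{Segal,Strauss}, without uniqueness or conservation of energy. In the critical case, regularity was proved in \cite{Struwe,Grillakis} and well-posedness in a Strichartz class in \cite{SS}. Spacetime bounds followed in \cite{BG} and, with exponential dependence on the energy, in \cite{Tao2}. Uniqueness outside the Strichartz class was obtained in higher dimensions in \cite{Planchon}, and in $\R^3$ under local energy inequalities in \cite{MP}. The recent paper \cite{MLS} treats subquintic growth and lists the unconditional quintic case as open.

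The slightly supercritical theory has dealt with regular data. It covers $a=1$ \cite{Tao} and $a\le4/3$ \cite{Shih} for radial data, a $\log\log$ factor for general data \cite{Roy}, and partial symmetry in higher dimensions \cite{BD}. Colombo and Haffter \cite{CH}, whose work is our starting point, treated the power $5+\delta$ with $\delta$ small in terms of the $\dot H^2\times H^1$ norm of the datum. A regular solution is also unique among weak solutions satisfying the energy inequality \cite{Struwe2}. For large powers in dimension $d\ge4$, smooth real solutions can blow up \cite{SWZ}; see also \cite{CIP}.

At the regularity of the energy, the known supercritical results are negative \cite{CCT,Lebeau,IMM}. In particular, by \cite{IMM}, whenever $F(s)/s^6$ increases to infinity there are data of bounded energy which tend to zero in $\HH$ while their solutions do not. The topology of $\EE$ in Theorem~\ref{thm:main} therefore cannot be replaced by that of $\HH$. As far as we know, Theorems~\ref{thm:main} and~\ref{thm:radial} are the first global well-posedness results in the energy space for an undamped energy-supercritical wave equation in $\R^3$.

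We approximate $f$ by nonlinearities that are cubic at infinity. An odd function $\varphi\in C^3(\R)$ is \emph{admissible with constant $G$} if $|\varphi''(s)|\le G|s|^3$ and $\varphi(s)/s^3$ is nonnegative, nondecreasing and eventually constant on $(0,\infty)$. A \emph{cell} is a set $Q=z_Q+\ell\Lambda(B_1)$, where $B_1$ is the open unit ball of $\R^4$, $\ell>0$ and $\Lambda$ is a proper orthochronous Lorentz transformation. Writing $z=(t,x)$, the \emph{mass} of $u$ in $Q$ is
\[
m(Q):=\ell^{-3}\int_Qu^2\,\mathrm dz .
\]
The following estimate is Lorentz invariant on its left-hand side and does not depend on the size of the nonlinearity.

\begin{theorem}[A priori bound on cells]\label{thm:cells}
There are universal constants $\beta,C$ with the following property. If $\varphi$ is admissible, $u$ solves $\partial_{tt}u-\Delta u+\varphi(u)=0$ with energy $E$, and $Q_1,Q_2,\dots$ are pairwise disjoint cells, then
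\[
\sum_k m(Q_k)^\beta\le CE^\beta .
\]
\end{theorem}

\begin{corollary}\label{cor:strichartz}
Let $B:=9\beta+2$. If $\varphi$ is admissible with constant $G$ and $u$ has energy at most $E$, then
\[
GE^{1/2}\int_\R\norm{u(t)}_{L^{18}}^3\,\mathrm dt\le C(1+G^{1/2}E)^B .
\]
\end{corollary}

This is a polynomial bound of the kind suggested in \cite{Tao2}. It also has consequences for the equation of \cite{CH}.

\begin{theorem}\label{thm:power}
Let $f(s)=|s|^{4+\delta}s$ with $0<\delta\le\frac14$. There is a universal $C$ such that the following holds.
\begin{enumerate}[(i)]
\item If $u,v$ are weak solutions on $[0,T]$ with the same datum, both bounded in $\HH$ by $R\ge1$, then $\norm{u[t]-v[t]}_\YY\le T\exp\big(CR^{6B}-\frac1{4\delta}\big)$.
\item If $\xi$ has energy $E$, $\norm{\nabla\xi}_\HH\le M_0$ and $\delta^{-1}\ge C\big((1+E)^B+\log(2+M_0)\big)$, then \eqref{eq:nlw} has a global solution which is bounded in $(\dot H^1\cap\dot H^2)\times H^1$ and scatters.
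\end{enumerate}
\end{theorem}

Thus any loss of uniqueness for the power $5+\delta$ is exponentially small in $1/\delta$. We do not settle large-data regularity for a fixed power $p>5$ in $\R^3$. Moreover, our $a_0$ is small, and without symmetry we do not reach $a=1$.

To prove Theorem~\ref{thm:main} we truncate $f$ at height $N$. By Corollary~\ref{cor:strichartz}, the truncated flow is Lipschitz in $\YY$ with constant $\exp(C(\log N)^{Ca})=N^{o(1)}$. An arbitrary weak solution solves the truncated equation up to an error $N^{-1/4}$ in the same weak norm, so it must be the limit of the truncated solutions. Balancing these two rates is in the spirit of Yudovich's theorem \cite{Yudovich}. The comparison itself is the error formula for Lipschitz semigroups \cite{Bressan}, which needs no estimate on the weak solution beyond its bound in $\HH$. Stability in a negative Sobolev norm was recently used for weak solutions of the energy-critical Schr\"odinger equation in \cite{CHS}.

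Theorem~\ref{thm:cells} is proved by a form of Bourgain's induction on energy \cite{Bourgain}. Around any point, a Morawetz estimate shows that at all but boundedly many scales the energy moves almost entirely along light rays through that point. At such scales a Lorentz boost removes most of the energy locally; boosts were used to lower the energy in \cite{KM}. We then choose the point so that a fixed fraction of the sum lives at these scales.

\section{Preliminaries}
\subsection{Admissible nonlinearities}
Let $\varphi$ be admissible and $\Phi(s):=\int_0^s\varphi$. Then $\Phi$ is even and nondecreasing in $|s|$, and
\begin{equation}\label{eq:structure}
s\varphi(s)\ge4\Phi(s)\ge0,\qquad |\varphi'(s)|\le Gs^4,\qquad|\varphi(s)|\le G|s|^5 .
\end{equation}
Since $\varphi$ is cubic at infinity, $u\mapsto\varphi(u)$ is Lipschitz from bounded subsets of $\dot H^1$ to $L^2$. The energy method therefore gives a continuous global flow $S(t)$ on $\HH$. It conserves the energy, formed with $\Phi$, and has finite speed of propagation. Until the end of Section~\ref{sec:stab}, a solution is an orbit of such a flow. We call it \emph{classical} if its datum is smooth and compactly supported. It is then of class $C^2$.

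The maps $u\mapsto cu$ and $u\mapsto\lambda^{1/2}u(\lambda\,\cdot)$ produce solutions for other admissible nonlinearities. The first multiplies the energy and all masses by $c^2$, and $G$ by $c^{-4}$. The second preserves the energy and $G$.

\subsection{Energy flux and cells}
With $\langle\cdot,\cdot\rangle$ the Minkowski product of signature $(-,+,+,+)$, the stress-energy tensor is
\[
\mathbf T(X,Y):=(Xu)(Yu)-\langle X,Y\rangle\big(\tfrac12|\nabla u|^2-\tfrac12|\partial_tu|^2+\Phi(u)\big).
\]
It is nonnegative on pairs of future causal vectors. The energy density is $e:=\mathbf T(\partial_t,\partial_t)$. For $b\in\R^3$ with $|b|\le1$ we set
\[
e_b:=\mathbf T(\partial_t,(1,b))=e+\partial_tu\;b\cdot\nabla u\ \ge\ \tfrac12|\nabla u+b\,\partial_tu|^2 .
\]
Let $u$ be classical with energy $E$, let $\psi:\R^3\to\R$ have Lipschitz constant less than $1$, and put $u_\psi(x):=u(\psi(x),x)$. Integrating $\partial_te=\dv(\partial_tu\nabla u)$ gives
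\begin{equation}\label{eq:flux}
\int e_{\nabla\psi}(\psi(x),x)\,\mathrm dx=E,\qquad\text{and hence}\qquad\int|\nabla u_\psi|^2\,\mathrm dx\le2E .
\end{equation}

For a cell $Q=z_Q+\ell\Lambda(B_1)$ write $\Lambda\partial_t=\gamma(1,\mathrm v)$. Then
\begin{equation}\label{eq:shape}
B(z_Q,\ell/(2\gamma))\subset Q\subset B(z_Q,2\gamma\ell),
\end{equation}
and $t-\mathrm v\cdot x$ varies in an interval of length $2\ell/\gamma$ on $Q$. By \eqref{eq:flux} and Sobolev's inequality on the hyperplanes $t-\mathrm v\cdot x=\text{const}$, we have $\int_Qu^6\lesssim\ell\gamma^{-1}E^3$. H\"older's inequality gives
\begin{equation}\label{eq:onecell}
m(Q)\lesssim\gamma^{-1/3}E .
\end{equation}
Poincar\'e transformations send cells to cells and preserve their masses.

\subsection{Strichartz and Sobolev inequalities}
If $\partial_{tt}w-\Delta w=H$ on an interval containing $t_0$, then (see \cite{Sogge})
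\begin{align}
\norm{w}_{L^3L^{18}}+\norm w_{L^4L^{12}}&\lesssim\norm{w[t_0]}_\HH+\norm H_{L^1L^2},\label{eq:str1}\\
\norm w_{L^4_{t,x}}+\norm{w[\cdot]}_{L^\infty(\dot H^{1/2}\times\dot H^{-1/2})}&\lesssim\norm{w[t_0]}_{\dot H^{1/2}\times\dot H^{-1/2}}+\norm H_{L^{4/3}_{t,x}} .\label{eq:str2}
\end{align}
The free group $U(t)$ is unitary on $\HH$ and on $\YY$, and $L^{12/11}\subset\dot H^{-5/4}$. With $P_M$ the dyadic Littlewood--Paley projections, the refined Sobolev inequality \cite{GMO} states that
\begin{equation}\label{eq:refined}
\norm h_{L^6}^3\lesssim\norm{\nabla h}_{L^2}\Big(\sup_MM^{-1/2}\norm{P_Mh}_{L^\infty}\Big)^2 .
\end{equation}

\subsection{Constants}
Implicit constants are universal unless we indicate otherwise. In particular they do not depend on $\varphi$. Before $\beta$ is fixed in Section~\ref{sec:cells}, they do not depend on $\beta$ either.

\section{Energy reduction by Lorentz boosts}
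In this section $u$ is a classical solution with energy $1$. Define
\[
b(z):=\frac{t\,x}{\max\{t^2,|x|^2\}},\qquad \mu:=\Big(\frac{e_{b(z)}}{|z|}+\frac{u^2}{|z|^3}\Big)\mathrm dz .
\]
The field $b$ satisfies $|b|\le1$ and $|\nabla_{t,x}b|\lesssim|z|^{-1}$. We show that $\mu$ has bounded mass, and that where $\mu$ is small $u$ agrees, in a suitable frame, with a solution of small energy. The first fact rests on the dilation identity of the critical theory \cite{Struwe,Grillakis,SS}.

\begin{lemma}[Morawetz estimate]\label{lem:morawetz}
We have $\mu(\R^4)\lesssim1$.
\end{lemma}
\begin{proof}
The region $|t|<|x|$ is foliated by the graphs of $\psi=\sigma|x|$, $|\sigma|<1$. On them $\nabla\psi=b$ and $\mathrm dz=|x|\,\mathrm d\sigma\,\mathrm dx$. So \eqref{eq:flux} and Hardy's inequality bound the measure of this region. Letting $\sigma\to1$ and using Fatou's lemma, we also obtain for $\tilde u(x):=u(|x|,x)$
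\begin{equation}\label{eq:cone}
\int|\nabla\tilde u|^2+\frac{\tilde u^2}{|x|^2}\,\mathrm dx\lesssim1 .
\end{equation}

By time reversal it remains to treat $|x|<t$, where $b=x/t$. Multiplying the equation by $Du:=t\partial_tu+x\cdot\nabla u+u$ yields
\[
\partial_t(te_b+u\partial_tu)-\dv\Big(Du\,\nabla u+x\big(\tfrac12|\partial_tu|^2-\tfrac12|\nabla u|^2-\Phi(u)\big)\Big)=4\Phi(u)-u\varphi(u)\le0 .
\]
On the mantle $|x|=t$ the boundary integrand equals $|x|(\partial_r\tilde u)^2+\tilde u\,\partial_r\tilde u$. With $n(t):=\frac12\int_{|x|<t}u^2\,\mathrm dx$, integration over the cone therefore gives
\[
t\int_{|x|<t}e_b\,\mathrm dx+n'(t)\le\int_{|x|<t}|x|(\partial_r\tilde u)^2+\tilde u\,\partial_r\tilde u\,\mathrm dx+\frac12\int_{|x|=t}\tilde u^2\,\mathrm dS .
\]
Divide by $t^2$ and integrate over $(0,T)$. By Fubini's theorem and \eqref{eq:cone}, the right-hand side is bounded uniformly in $T$. Since $n(t)=O(t^3)$ near $0$, we have $\int_0^Tn't^{-2}\,\mathrm dt\ge2\int_0^Tnt^{-3}\,\mathrm dt$. The claim follows as $T\to\infty$.
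\end{proof}

\begin{lemma}[Energy reduction]\label{lem:boost}
Let $z_*\ne0$ and $0<\eps\le\frac12$, and assume that $\mu(B(z_*,|z_*|/4))\le\eps^{18}$. Then there are a Poincar\'e transformation $\Pi$ and a solution $v$ with energy at most $C_1\eps^{1/2}$ such that
\[
u\circ\Pi=v\qquad\text{on }\ \Pi^{-1}B\big(z_*,\eps^3|z_*|/200\big).
\]
Here $C_1$ is universal.
\end{lemma}
\begin{proof}
By scaling let $|z_*|=1$. Put $b_*:=b(z_*)$ and $V:=(1,b_*)$. Let
\[
X:=\gamma\big((1-\eps)V+\eps\partial_t\big)=\gamma\big(1,(1-\eps)b_*\big),
\]
with $\gamma$ chosen so that $\langle X,X\rangle=-1$. Then $\gamma\le\eps^{-1/2}$. Let $\Lambda$ be the boost sending $\partial_t$ to $X$, and set $\Pi z':=z_*+\Lambda z'$. The function $u':=u\circ\Pi$ solves the same equation, and its energy density is $e'=\mathbf T(X,X)\circ\Pi$.

Since $2\partial_t-V$ is future causal, $\mathbf T(V,V)\le2e_{b_*}$. Hence $\mathbf T(X,X)\le\gamma^2(2e_{b_*}+\eps^2e)$. On $B(z_*,\eps^2)$ we have $|e_{b_*}-e_b|\le|b_*-b|\,e\lesssim\eps^2e$, and so
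\[
\mathbf T(X,X)\lesssim\eps^{-1}e_b+\eps e\qquad\text{on }B(z_*,\eps^2).
\]
Let $\ell:=\eps^{5/2}/100$ and $Z:=\{|t'|<\ell,\ |x'|<6\ell\}$. Then $\Pi Z\subset B(z_*,14\gamma\ell)\subset B(z_*,\eps^2)$. By conservation of energy, $\int_{\Pi Z}e\lesssim\gamma\ell$. As $\Pi$ preserves volume,
\[
\frac1\ell\int_Ze'+\frac{(u')^2}{\ell^2}\,\mathrm dz'\lesssim\big(\eps^{-1}\ell^{-1}+\ell^{-3}\big)\eps^{18}+\eps\gamma\lesssim\eps^{1/2}.
\]
So there is $t_0'\in(-\ell,\ell)$ for which the integral of $e'+\ell^{-2}(u')^2$ over the slice $Z\cap\{t'=t_0'\}$ is $O(\eps^{1/2})$.

Take a cutoff $0\le\chi\le1$ supported in $|x'|<6\ell$, equal to $1$ on $|x'|\le5\ell$, with $|\nabla\chi|\lesssim\ell^{-1}$. Let $v$ be the solution with $v[t_0']=\chi u'[t_0']$. Its energy is $O(\eps^{1/2})$, because $\Phi(\chi u')\le\Phi(u')$. By finite speed of propagation $v=u'$ on $\{|z'|<\ell\}$. By \eqref{eq:shape}, the image of this ball under $\Pi$ contains $B(z_*,\eps^3/200)$.
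\end{proof}

\section{Proof of Theorem~\ref{thm:cells} and Corollary~\ref{cor:strichartz}}\label{sec:cells}
We first select a point from which a given measure is spread over many dyadic scales.

\begin{lemma}[Choice of the vertex]\label{lem:vertex}
For every $n\in\mathbb N$ there is $\theta_n>0$ with the following property. Let $\nu$ be a finitely supported positive measure on $\R^4$ with total mass $|\nu|>0$, all of whose atoms are at most $\theta_n|\nu|$. Then there is $z_0$ such that, with $A_j:=\{2^j\le|z-z_0|<2^{j+1}\}$,
\[
\sum_{j\notin\mathcal B}\nu(A_j)\ge\theta_n|\nu|\qquad\text{for every }\mathcal B\subset\mathbb Z\text{ with at most }n\text{ elements}.
\]
\end{lemma}
\begin{proof}
Fix $\kappa\in(0,1)$ such that any closed ball of radius $4r$ is covered by at most $(2\kappa)^{-1}$ closed balls of radius $r/2$. Let $\theta_n:=\kappa^{n+2}/2$ and $\nu_0:=\nu$. For $0\le k\le n+1$, choose a closed ball $D_{k+1}$ of least radius $r_{k+1}$ with $\nu_k(D_{k+1})\ge\kappa|\nu_k|$, and let $\nu_{k+1}$ be the restriction of $\nu_k$ to $D_{k+1}$. Then $|\nu_k|\ge\kappa^k|\nu|$, and the assumption on the atoms gives $r_{k+1}>0$. By minimality, every closed ball of radius $4r_{k+1}$ has $\nu_k$-measure at most $|\nu_k|/2$.

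Take $z_0$ in the support of $\nu_{n+2}$. For $1\le k\le n+1$, the measure $\nu_k$ is supported in $\{|z-z_0|\le2r_k\}$. Hence the annulus $\{4r_{k+1}<|z-z_0|\le2r_k\}$ has $\nu$-measure at least $|\nu_k|/2\ge\theta_n|\nu|$. In particular the radii decrease, and no $A_j$ meets two of these $n+1$ annuli. One of them therefore avoids all $A_j$ with $j\in\mathcal B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells}]
Let $\beta\ge120$, to be chosen at the end, and let $K\in\mathbb N$. Denote by $\mathcal C_K$ the supremum of $E^{-\beta}\sum m(Q_k)^\beta$ over all admissible $\varphi$, all nonzero solutions and all families of at most $K$ disjoint cells. By continuity of the flow, classical solutions give the same supremum. So $\mathcal C_K<\infty$ by \eqref{eq:onecell}. We must bound $\mathcal C_K$ independently of $K$.

Choose a classical solution, normalized to have energy $1$, and cells such that
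\[
\Sigma:=\sum_km(Q_k)^\beta\ge\mathcal C_K/2 .
\]
Let $\nu$ give weight $m(Q_k)^\beta$ to the center of $Q_k$. Fix $\eps_*\le2^{-4}$ with $C_1\eps_*^{1/4}\le1$.

\smallskip
\emph{Step 1: A fixed fraction of $\Sigma$ lies at scales where $\mu$ is small.}
For any choice of origin, define $\eps_j>0$ by
\[
\eps_j^{18}:=\mu\big(\{2^{j-1}\le|z|\le2^{j+2}\}\big)+2^{-|j|}.
\]
By Lemma~\ref{lem:morawetz}, $\sum_j\eps_j^{18}\lesssim1$. Call $j$ \emph{good} if $\eps_j\le\eps_*$. The number of other indices is at most a universal $n$. Let $\theta:=\theta_n$, which does not depend on $\beta$ or $K$.

If $\nu$ has an atom larger than $\theta\Sigma$, then $\Sigma\le C^\beta/\theta$ by \eqref{eq:onecell}, and we are done. Otherwise we put the origin at the point of Lemma~\ref{lem:vertex} and get
\begin{equation}\label{eq:fraction}
\theta\Sigma\le\sum_{j\text{ good}}\nu(A_j).
\end{equation}
A cell with parameters $\gamma,\ell$ and center in a good shell $A_j$ is called \emph{small} if $\gamma\ell\le\eps_j^32^j/800$, and \emph{large} otherwise.

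\smallskip
\emph{Step 2: The small cells contribute at most $C2^{120-\beta}\mathcal C_K$.}
Cover a good shell $A_j$ by $O(\eps_j^{-12})$ balls of radius $\eps_j^32^j/400$ with centers $z_*\in A_j$. By \eqref{eq:shape}, each small cell centered in $A_j$ lies in one of the balls $B(z_*,\eps_j^3|z_*|/200)$. Lemma~\ref{lem:boost} applies to each of them with $\eps=\eps_j$, and gives a solution $v$ with energy at most $C_1\eps_j^{1/2}\le\eps_j^{1/4}$.

The preimages under $\Pi$ of the cells in that ball are disjoint cells, in which $v$ has the same masses. By the definition of $\mathcal C_K$ they contribute at most $\mathcal C_K\eps_j^{\beta/4}$. The total over all good shells is therefore
\[
\lesssim\mathcal C_K\sum_{j\text{ good}}\eps_j^{18}\,\eps_j^{\beta/4-30}\lesssim2^{120-\beta}\mathcal C_K .
\]

\smallskip
\emph{Step 3: The large cells contribute at most $C^\beta$.}
Let $Q$ be large with center in $A_j$. By \eqref{eq:shape} and the definition of $\mu$,
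\[
m(Q)\le\ell^{-3}(2^{j+1}+2\gamma\ell)^3\mu(Q).
\]
If $\gamma\ell\ge2^j/4$, this gives $m(Q)\lesssim\gamma^3\mu(Q)\lesssim\gamma^3\mu(Q)^{1/2}$. If not, then $Q\subset\{2^{j-1}\le|z|\le2^{j+2}\}$, so $\mu(Q)\le\eps_j^{18}$ and
\[
m(Q)\lesssim\gamma^3\eps_j^{-9}\mu(Q)\le\gamma^3\mu(Q)^{1/2}.
\]
In both cases \eqref{eq:onecell} yields
\[
m(Q)^\beta\le C^\beta\gamma^{6-(\beta-2)/3}\mu(Q)\le C^\beta\mu(Q).
\]
The cells are disjoint, so Lemma~\ref{lem:morawetz} bounds the sum.

\smallskip
\emph{Step 4: Conclusion.}
Inserting Steps 2 and 3 in \eqref{eq:fraction} gives $\theta\Sigma\le C^\beta+C2^{120-\beta}\Sigma$. We fix $\beta$ so large that $C2^{120-\beta}\le\theta/2$. Then $\mathcal C_K\le2\Sigma\le4C^\beta/\theta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strichartz}]
We use a concentration argument as in \cite{Tao2}. Replacing $u$ by $G^{1/4}u$ and increasing $E$ if necessary, we may assume $G=1$ and $E\ge1$. The norms in \eqref{eq:str1} are finite on compact intervals. If $\norm u_{L^4(I,L^{12})}\le1$, then
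\[
\norm{\varphi(u)}_{L^1(I,L^2)}\le\norm u_{L^4(I,L^{12})}^4\norm u_{L^\infty L^6}\lesssim E^{1/2},
\]
and so $\norm u_{L^3(I,L^{18})}\lesssim E^{1/2}$.

Suppose now that $\norm u_{L^4(I,L^{12})}=1$. We claim that $I\times\R^3$ contains a Euclidean ball of mass $\gtrsim E^{-8}$. Bernstein's inequality gives
\[
\norm{P_{\le N}u}_{L^4(I,L^{12})}\lesssim(N|I|)^{1/4}E^{1/2},
\]
which is at most $\frac12$ for a suitable $N\sim E^{-2}|I|^{-1}$. Since $\norm{\cdot}_{L^4L^{12}}\le\norm\cdot_{L^3L^{18}}^{3/4}\norm\cdot_{L^\infty L^6}^{1/4}$, there is $t_0\in I$ with $\norm{P_{>N}u(t_0)}_{L^6}\gtrsim E^{-3/2}$. By \eqref{eq:refined}, for some $M\gtrsim N$,
\[
M^{1/2}E^{-5/2}\lesssim\norm{P_Mu(t_0)}_{L^\infty}\lesssim M^{3/2}\sup_y\norm{u(t_0)}_{L^2(B(y,1/M))}.
\]
So $\norm{u(t_0)}_{L^2(D)}\gtrsim M^{-1}E^{-5/2}$ for some ball $D$ of radius $1/M$.

As $\norm{\partial_tu}_{L^2}\lesssim E^{1/2}$, this lower bound persists for $|t-t_0|\le\tau:=cE^{-3}M^{-1}$. For small $c$ we have $\tau\le|I|/2$, so it holds on a subinterval of $I$ of length $\tau$. Let $I'$ be the middle third of that subinterval. Cover $I'\times D$ by $O((M\tau)^{-3})$ balls of radius $\tau/3$ centered in $I'\times D$. They lie in $I\times\R^3$, and one of them satisfies $\int u^2\gtrsim\tau^4ME^{-5}$. Its mass is $\gtrsim\tau ME^{-5}\sim E^{-8}$, as claimed.

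By Theorem~\ref{thm:cells}, there are at most $O(E^{9\beta})$ intervals of this kind with disjoint interiors. Hence $\int_\R\norm u_{L^{18}}^3\,\mathrm dt\lesssim E^{9\beta+3/2}$.
\end{proof}

\section{Stability in a negative Sobolev norm}\label{sec:stab}
Here $\varphi$ is admissible with constant $G\ge1$, and $S(t)$ is its flow. We prove that $S(t)$ is Lipschitz in $\YY$, and deduce that it approximates every function of bounded $\HH$ norm that almost solves the equation.

\begin{prop}[Lipschitz bound]\label{prop:lip}
Let $\xi,\eta\in\HH$ have energy at most $E$, and let $\mathcal X$ be $\HH$ or $\YY$. Then for all $t$
\[
\norm{S(t)\xi-S(t)\eta}_{\mathcal X}\le\exp\big(C(1+G^{1/2}E)^B\big)\norm{\xi-\eta}_{\mathcal X}.
\]
\end{prop}
\begin{proof}
Let $u,v$ be the two solutions. Then $w:=u-v$ solves $\partial_{tt}w-\Delta w=-Vw$ with $V:=\int_0^1\varphi'(v+\sigma w)\,\mathrm d\sigma$. By the Sobolev and H\"older inequalities,
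\[
\norm V_{L^3}\lesssim\norm{\nabla V}_{L^{3/2}}\lesssim GE^{1/2}\big(\norm u_{L^{18}}^3+\norm v_{L^{18}}^3\big)=:k(t),
\]
and Corollary~\ref{cor:strichartz} gives $\int_\R k\lesssim(1+G^{1/2}E)^B$. Since $\norm{Vw}_{L^2}\lesssim k\norm w_{\dot H^1}$, the case $\mathcal X=\HH$ follows from Duhamel's formula and Gronwall's inequality.

Now let $\xi-\eta\in\YY$. Then $w(0)\in L^2$ by interpolation, so $w$ is bounded in $L^2\cap L^6$ on compact time intervals. Since
\begin{equation}\label{eq:crude}
\norm{\varphi(u)-\varphi(v)}_{L^{12/11}}\lesssim G\big(\norm u_{L^6}+\norm v_{L^6}\big)^4\norm{u-v}_{L^4},
\end{equation}
Duhamel's formula shows that $w[\cdot]$ is continuous in $\YY$. For a test function $h$, the Sobolev embeddings give
\[
\norm{Vh}_{\dot H^{1/4}}\lesssim\norm{\nabla(Vh)}_{L^{4/3}}\le\norm{\nabla V}_{L^{3/2}}\norm h_{L^{12}}+\norm V_{L^3}\norm{\nabla h}_{L^{12/5}}\lesssim k\norm h_{\dot H^{5/4}} .
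\]
By duality, $\norm{Vw}_{\dot H^{-5/4}}\lesssim k\norm w_{\dot H^{-1/4}}$. Gronwall's inequality applies again.
\end{proof}

Data of $\HH$ norm at most $R\ge1$ have energy $O(GR^6)$. On the union of their orbits, Proposition~\ref{prop:lip} therefore holds with the constant
\begin{equation}\label{eq:L}
L(G,R):=\exp\big(C(G^{1/2}R^2)^{3B}\big).
\end{equation}

\begin{prop}[Comparison with the flow]\label{prop:compare}
Let $u[\cdot]:[0,T]\to\HH$ be weakly continuous with norm at most $R\ge1$. Assume that $\partial_{tt}u-\Delta u+\varphi(u)=\rho$ in distributions, where $\rho\in L^1([0,T],L^{12/11})$. Then for $t\in[0,T]$
\[
\norm{u[t]-S(t)u[0]}_\YY\lesssim L(G,R)\int_0^t\norm{\rho(s)}_{L^{12/11}}\,\mathrm ds .
\]
\end{prop}
\begin{proof}
Fix $\tau$, let $v[s]:=S(s)u[\tau]$ and $w(s):=u(\tau+s)-v(s)$. Then $w[0]=0$ and $w[\cdot]$ is bounded in $\HH$. Thus $\norm{w(s)}_{L^2}\le C_{G,R}\,s$ and, by interpolation with $L^6$, $\norm{w(s)}_{L^4}\le C_{G,R}\,s^{1/4}$. Distributional solutions of the linear wave equation are unique, so $w$ is given by Duhamel's formula. With \eqref{eq:crude} we obtain
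\[
\norm{u[\tau+h]-S(h)u[\tau]}_\YY\le C\int_\tau^{\tau+h}\norm\rho_{L^{12/11}}\,\mathrm ds+C_{G,R}\,h^{5/4}.
\]
Let $h:=t/n$ and $t_k:=kh$. We have
\[
u[t]-S(t)u[0]=\sum_{k=0}^{n-1}\Big(S(t-t_{k+1})u[t_{k+1}]-S(t-t_{k+1})S(h)u[t_k]\Big).
\]
Each term is a difference of two exact solutions, so Proposition~\ref{prop:lip} applies to it with the constant \eqref{eq:L}. The terms $h^{5/4}$ add up to $th^{1/4}$, which vanishes as $n\to\infty$.
\end{proof}

\section{Truncation and compactness}
Let $f$ be $s^5\log^a(2+s^2)$ with $0\le a\le\frac43$, or $|s|^{4+\delta}s$ with $0<\delta\le\frac14$. Put $q(s):=f(s)/s^3$. Fix a smooth nondecreasing $\vartheta$ on $[0,\infty)$ with $\vartheta(s)\le s$, which equals $s$ on $[0,1]$ and is constant on $[2,\infty)$. For $N\ge2$ define
\[
f_N(s):=s^3q\big(N\vartheta(|s|/N)\big).
\]
Then $f_N=f$ on $[-N,N]$ and $|f_N|\le|f|$. Direct differentiation shows that $f_N$ is admissible with constant $G_N=C\log^aN$ in the first case and $G_N=CN^\delta$ in the second. We write $S_N$ and $E_N\le E$ for its flow and its energy. In both cases $|f(s)|\lesssim|s|^{21/4}$ for $|s|\ge1$. Hence $|f-f_N|(s)\lesssim N^{-1/4}|s|^{11/2}$, and
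\begin{equation}\label{eq:tail}
\norm{f(u)-f_N(u)}_{L^{12/11}}\lesssim N^{-1/4}\norm u_{L^6}^{11/2}.
\end{equation}

Once uniqueness is known, reversibility turns the energy inequality into an identity.

\begin{lemma}\label{lem:soft}
Let $\mathcal D$ be $\EE$ or its radial part. Assume that two global weak solutions of \eqref{eq:nlw} with values in $\mathcal D$ and bounded energy coincide whenever they have the same datum. Then every $\xi\in\mathcal D$ has such a solution, its energy is constant, and $(t,\xi)\mapsto u[t]$ is continuous from $\R\times\mathcal D$ to $\mathcal D$.
\end{lemma}
\begin{proof}
Let $u_n$ be global weak solutions for the nonlinearity $f$, or for $f_n$, with uniformly bounded energies. They are bounded in $\HH$, and hence precompact in $C_{loc}(\R,L^2_{loc})$. The nonlinear terms are bounded in $L^\infty L^{12/11}_{loc}$, so the $\partial_tu_n$ are equicontinuous in the sense of distributions. Along a subsequence we may therefore pass to the limit in the equation. We obtain a weak solution $u$ of \eqref{eq:nlw} with $u_n[t_n]\rightharpoonup u[t]$ in $\HH$ whenever $t_n\to t$. Each of the three terms of the energy is lower semicontinuous under this convergence; for the potential term this is Fatou's lemma.

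Taking $u_n[t]=S_n(t)\xi$ gives a solution with $E(u[t])\le E(\xi)$ for all $t\in\R$. Apply the same construction to the datum $u[t]$. By uniqueness it produces $u(t+\cdot)$, and evaluating at time $-t$ gives $E(\xi)\le E(u[t])$.

Finally let $\xi_n\to\xi$ in $\mathcal D$ and $t_n\to t$. By compactness and uniqueness, the corresponding solutions satisfy $u_n[t_n]\rightharpoonup u[t]$. Their energies $E(\xi_n)$ converge to $E(u[t])$. So each of the three lower semicontinuous terms converges, and $u_n[t_n]\to u[t]$ in $\EE$.
\end{proof}

\section{Proof of Theorems~\ref{thm:radial} and~\ref{thm:power}}
\begin{proof}[Proof of Theorem~\ref{thm:radial}]
By Lemma~\ref{lem:soft} we only have to prove uniqueness. Write $g(s):=\log^a(2+s^2)$, so that $F\sim s^6g$ and $sf\ge6F$.

\smallskip
\emph{Step 1: A radial weak solution with energy at most $E_*$ on a compact interval $J$ satisfies}
\begin{equation}\label{eq:L8}
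\int_J\int u^8g(u)^{5/4}\,\mathrm dx\,\mathrm dt\lesssim E_*^{3/2}.
\end{equation}
For smooth solutions this is the argument of \cite{GSV,Tao,Shih}. We check that it survives a possible singularity on the axis. First, with $r=|x|$,
\begin{equation}\label{eq:radsob}
r^2u^4g(u)^{1/2}\lesssim r^2\int_0^{|u|}\sqrt F\,\mathrm ds\le\int_r^\infty\sqrt{F(u)}\,|\partial_ru|\,\varrho^2\,\mathrm d\varrho\lesssim E_* .
\end{equation}
In particular $u$ is bounded away from $r=0$. There $y:=ru$ solves $\partial_{tt}y-\partial_{rr}y=-rf(u)$ with a locally bounded source. Mollification therefore justifies, for $r>0$, the identity
\[
\partial_t(\partial_ty\,\partial_ry)=\partial_r\Big(\tfrac12|\partial_ty|^2+\tfrac12|\partial_ry|^2-r^2F(u)\Big)-r\big(uf(u)-2F(u)\big).
\]
All densities in the first two terms are integrable in $r$, with integrals $O(E_*)$. Test with $\min\{1,(r-\sigma)_+/\eps\}$, discard the nonnegative kinetic term, and let $\sigma\to0$. With $\chi:=\min\{1,r/\eps\}$ we get
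\[
\int_J\int_0^\infty\chi\,r\big(uf(u)-2F(u)\big)-\chi'r^2F(u)\,\mathrm dr\,\mathrm dt\lesssim E_* .
\]
Since $r\chi'\le\chi$ and $uf-3F\ge3F$, letting $\eps\to0$ gives $\int_J\int F(u)|x|^{-1}\,\mathrm dx\,\mathrm dt\lesssim E_*$. By \eqref{eq:radsob} we have $u^2g(u)^{1/4}\lesssim E_*^{1/2}|x|^{-1}$, and \eqref{eq:L8} follows.

\smallskip
\emph{Step 2: Two such solutions with $u[t_0]=v[t_0]$ agree near $t_0$.}
Let $J$ be a compact neighborhood of $t_0$. Put $w:=u-v$, $h:=\max\{|u|,|v|\}$ and
\[
\eta:=\int_J\int h^8g(h)^{5/4}\,\mathrm dx\,\mathrm dt .
\]
By Step 1, $\eta\to0$ as $J$ shrinks. The function $w$ is bounded in $L^2\cap L^6$ on $J$, so $w\in L^4_{t,x}$. Splitting into the sets $h\le N$ and $h>N$, write $f(u)-f(v)=V_Nw+\rho_N$ with
\[
|V_N|\lesssim h^4g(h)\mathbf 1_{h\le N},\qquad|\rho_N|\lesssim h^5g(h)\mathbf 1_{h>N}.
\]
As $a\le\frac43$,
\[
\norm{V_N}_{L^2_{t,x}}^2\lesssim\eta\,g(N)^{3/4}\lesssim\eta\log N,\qquad\norm{\rho_N}_{L^{4/3}_{t,x}}^{4/3}\lesssim\eta N^{-1}.
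\]
Divide $J$ into $O(1+\eta\log N)$ intervals on which $\norm{V_N}_{L^2_{t,x}}$ is below a small universal constant. Applying \eqref{eq:str2} successively, starting from $t_0$, gives
\[
\norm w_{L^4(J\times\R^3)}\lesssim N^{C\eta}N^{-3/4}\eta^{3/4}.
\]
For small $\eta$ this tends to zero as $N\to\infty$. The set of times where $u[t]=v[t]$ is thus open, and it is closed by weak continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Take $N:=\exp(1/\delta)$, so that $G_N\lesssim1$. For (i), compare both $u$ and $v$ with $S_N(t)u[0]$, using Proposition~\ref{prop:compare} and \eqref{eq:tail}.

For (ii), let $u_N[t]:=S_N(t)\xi$. Apply Proposition~\ref{prop:lip} in $\HH$ to $\xi$ and its translates. This gives $\norm{\nabla u_N[t]}_\HH\le\exp(C(1+E)^B)M_0$. Hence
\begin{equation}\label{eq:agmon}
\norm{u_N}_{L^\infty}^2\lesssim\sup_t\norm{\nabla u_N}_{L^2}\norm{\nabla^2u_N}_{L^2}\lesssim E^{1/2}\exp\big(C(1+E)^B\big)M_0 .
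\end{equation}
Under our assumption on $\delta$ it follows that $|u_N|\le N$, so $u_N$ solves \eqref{eq:nlw}. It scatters because, by Corollary~\ref{cor:strichartz},
\begin{equation}\label{eq:L1L2}
\int_\R\norm{f_N(u_N)}_{L^2}\,\mathrm dt\le G_N\int_\R\norm{u_N}_{L^{18}}^3\norm{u_N}_{L^6}^2\,\mathrm dt<\infty .\qedhere
\end{equation}
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
Let $a_0:=2/(3B)$ and $0\le a<a_0$. For fixed $R\ge1$, the constant $L_N:=L(G_N,R)$ of \eqref{eq:L} satisfies
\begin{equation}\label{eq:subpoly}
\log L_N\lesssim R^{6B}(\log N)^{a/a_0}=o(\log N)\qquad\text{as }N\to\infty .
\end{equation}
From now on constants may depend on $a$ and $R$. We write $u_N[t]:=S_N(t)\xi$.

\smallskip
\emph{Step 1: Uniqueness, conservation and continuity.}
Let $u$ be a weak solution on $[0,T]$ with datum $\xi$, and let $R\ge1$ bound its norm in $\HH$. It solves the equation with nonlinearity $f_N$ and source $f_N(u)-f(u)$. By Proposition~\ref{prop:compare}, \eqref{eq:tail} and \eqref{eq:subpoly},
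\begin{equation}\label{eq:limit}
\norm{u[t]-u_N[t]}_\YY\lesssim TL_NN^{-1/4}\longrightarrow0 .
\end{equation}
So $u[t]$ is determined by $\xi$. Negative times follow by reversal. Lemma~\ref{lem:soft} now gives (i) and (ii).

\smallskip
\emph{Step 2: The approximation is uniform in time.}
Choose $R\ge1$ with $R^2\ge2E(\xi)$, so that $u$ and all the $u_N$ are bounded by $R$ in $\HH$. We have
\[
|f_{2N}-f_N|(s)\lesssim G_{2N}N^{-5/2}|s|^{15/2},\qquad\big\lVert|h|^{15/2}\big\rVert_{L^{12/11}}\le\norm h_{L^{18}}^3\norm h_{L^6}^{9/2}.
\]
Applying Corollary~\ref{cor:strichartz} to $u_{2N}$ therefore gives
\[
\int_\R\norm{(f_{2N}-f_N)(u_{2N})}_{L^{12/11}}\,\mathrm dt\lesssim N^{-5/2}(\log N)^C .
\]
By Proposition~\ref{prop:compare} and \eqref{eq:subpoly}, $\sup_t\norm{u_{2N}[t]-u_N[t]}_\YY\lesssim N^{-2}$. Summing over $N,2N,4N,\dots$ and using \eqref{eq:limit}, we find
\begin{equation}\label{eq:uniform}
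\sup_{t\in\R}\norm{u[t]-u_N[t]}_\YY\lesssim N^{-2}.
\end{equation}
For two solutions with $0<d:=\norm{u[0]-v[0]}_\YY\le\frac12$, take $N=1/d$. Then \eqref{eq:uniform} and Proposition~\ref{prop:lip} bound their distance at all times by $Cd^2+L_{1/d}\,d$. With \eqref{eq:subpoly} this proves (iii).

\smallskip
\emph{Step 3: Scattering.}
We consider $t\to+\infty$. By \eqref{eq:L1L2}, $U(-t)u_N[t]$ converges in $\HH$ to some $\zeta_N$. By \eqref{eq:uniform}, every weak limit point $\zeta$ of the bounded family $U(-t)u[t]$ satisfies
\[
\norm{\zeta-\zeta_N}_\YY\lesssim N^{-2}\qquad\text{for all }N .
\]
So there is only one limit point, and $U(-t)u[t]\rightharpoonup\zeta$ in $\HH$. Since $\frac12\norm{u[t]}_\HH^2\le E(\xi)$, the convergence is strong once we show
\begin{equation}\label{eq:noloss}
E(\xi)\le\tfrac12\norm\zeta_\HH^2 .
\end{equation}

For $T>0$ set
\[
\eta_N:=S_N(-T)U(T)\zeta,\qquad\eta_N':=S_N(-T)U(T)\zeta_N .
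\]
Both $\zeta$ and $\zeta_N$ have norm at most $R$ in $\HH$, so Proposition~\ref{prop:lip} gives
\[
\norm{\eta_N-\eta_N'}_\YY\lesssim L_NN^{-2},\qquad\norm{\eta_N'-\xi}_\HH\le L_N\norm{U(T)\zeta_N-u_N[T]}_\HH .
\]
For fixed $N$ the last quantity tends to zero as $T\to\infty$. Moreover $E_N(\eta_N)=E_N(U(T)\zeta)\to\frac12\norm\zeta_\HH^2$, because free waves of finite energy tend to zero in $L^6$. Choosing $T=T_N$ large enough, we obtain $\eta_N\rightharpoonup\xi$ in $\HH$ and $E_N(\eta_N)\to\frac12\norm\zeta_\HH^2$. Lower semicontinuity, as in Lemma~\ref{lem:soft}, gives \eqref{eq:noloss}. This proves (iv).

\smallskip
\emph{Step 4: Regularity.}
Assume $\nabla\xi\in\HH$. Proposition~\ref{prop:lip}, applied to translates of $\xi$, gives $\norm{\nabla u_N[t]}_\HH\le L_N\norm{\nabla\xi}_\HH$. As in \eqref{eq:agmon},
\[
\norm{u_N}_{L^\infty}^2\lesssim L_N\norm{\nabla\xi}_\HH .
\]
By \eqref{eq:subpoly}, $|u_N|\le N$ for $N$ large. Then $u_N$ solves \eqref{eq:nlw}, and it equals $u$ by Step 1. In particular $u$ is bounded, so higher regularity of the datum propagates by the standard energy estimates \cite{Sogge}. This proves (v).\qed

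\end{document}
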